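\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}
\def\cL{\mathcal{L}}
\def\cH{\mathcal{H}}
\def\cR{\mathcal{R}}
\def\cA{\mathcal{A}}
\def\cM{\mathcal{M}}
\def\cF{\mathcal{F}}
\def\cD{\mathcal{D}}
\def\eps{\varepsilon}
\def\sech{\operatorname{sech}}
\def\dist{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill $\Box$\medskip}
\allowdisplaybreaks

\begin{document}
\title{\bf Curved fronts of reaction-diffusion systems without a comparison principle}
\author{Claude}
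\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper constructs pyramidal and other curved traveling fronts for general reaction-diffusion systems in any dimension, assuming only that a spectrally stable planar front or pulse with nonzero speed exists. Every translating graph of the forced mean curvature flow with small slope gives a traveling front. Conversely, every almost planar traveling front stays close to such a graph. The fronts are locally unique, stable under bounded perturbations, and asymptotically stable under perturbations which vanish where the interface becomes flat. Finally, an arbitrary Lipschitz interface of small slope $\delta$ is shown to follow the forced mean curvature flow for all time, with an error $O(\delta)$.
\vskip 0.1cm
\noindent\textit{Keywords. Curved front; Pyramidal front; Reaction-diffusion system; Forced mean curvature flow; Uniqueness; Stability.}
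\end{abstract}

\section{Introduction}
\noindent
This paper deals with reaction-diffusion systems
\be\label{rd}
u_t=D(\Delta u+u_{yy})+f(u),\qquad (x,y)\in\R^n\times\R,\quad u\in\R^m,
\ee
where $n,m\ge1$. The symbols $\nabla$ and $\Delta$ always refer to the variable $x$ alone. We assume that
\begin{itemize}
\item[(F)] the matrix $D$ is symmetric and positive definite, and $f\in C^\infty(\R^m;\R^m)$.
\end{itemize}
No monotonicity or variational structure is imposed. An example to keep in mind is the FitzHugh--Nagumo system with diffusion in both components.

Let us first recall what is known when a comparison principle holds. The scalar unbalanced bistable equation has V-shaped and conical fronts \cite{HMR,NT}, pyramidal fronts \cite{KT,T1,T2}, and fronts associated with general convex sets \cite{T3}. V-shaped and pyramidal fronts also exist for monotone systems \cite{W,WLR}. Guo, Li, Liu and Wang \cite{GLLW} proved existence, uniqueness and stability of curved fronts in spatially periodic media. All these works depend on the maximum principle.

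For general systems, the natural starting point is a spectrally stable planar wave. We therefore assume that
\begin{itemize}
\item[(H1)] \eqref{rd} has a nonconstant solution $\phi(y-ct)$ with $c>0$ and with finite limits $\phi_\pm=\phi(\pm\infty)$, possibly equal.
\end{itemize}
Let $\cL_k=D(\partial_z^2-k^2)+c\partial_z+f'(\phi)$ act on $L^2(\R;\mathbb C^m)$, and write $\ip{v}{w}=\int_\R v\cdot w\,dz$.
\begin{itemize}
\item[(H2)] Zero is an algebraically simple eigenvalue of $\cL_0$, with eigenfunction $\phi'$, and the rest of the spectrum lies in $\{\operatorname{Re}\le-\lambda\}$ for some $\lambda>0$. We denote by $\psi$ the solution of $\cL_0^*\psi=0$ with $\ip{\psi}{\phi'}=1$.
\item[(H3)] The spectrum of $\cL_k$ lies in $\{\operatorname{Re}<0\}$ for every $k>0$, and $d:=\ip{\psi}{D\phi'}>0$.
\end{itemize}
These are the usual spectral hypotheses, see \cite{RW}. If $D=I$, then (H3) follows from (H2). This covers the FitzHugh--Nagumo pulses of Cornwell and Jones \cite{CJ}.

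Much less is known in this generality. Kapitula \cite{K} proved the stability of the planar wave under localized perturbations when $D=I$. Recently, de Rijk and van Winden \cite{RW} treated general $D$ and small bounded perturbations, and described the interface by a viscous Hamilton--Jacobi equation. For the scalar case, see \cite{MN,RR}. In \cite{K,RW} the interface stays within a small distance of a hyperplane, which excludes cones and pyramids. Haragus and Scheel \cite{HS} proved existence and stability of almost planar corners in the plane. Their method, spatial dynamics, treats one variable along the interface as time, and so does not apply to a pyramid. To our knowledge, it has remained open whether spectral stability alone implies the existence and stability of pyramidal fronts.

We answer this question for all shapes of small slope. Throughout the paper, (F) and (H1)--(H3) are in force. An interface $y=\gamma(t,x)$ is expected to move by the forced mean curvature flow
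\be\label{mcf}
\gamma_t=\sqrt{1+|\nabla\gamma|^2}\,\Big(c+d\operatorname{div}\frac{\nabla\gamma}{\sqrt{1+|\nabla\gamma|^2}}\Big).
\ee

\begin{definition}
A translator of slope $\delta$ is a smooth function $h$ on $\R^n$, with $\sup|\nabla h|=\delta$, such that $h(x)+c_*t$ solves \eqref{mcf} for some constant $c_*$. We set
$$\Gamma(x)=\delta^2-|\nabla h(x)|^2,\qquad U_h(x,y)=\phi\Big(\frac{y-h(x)}{\sqrt{1+|\nabla h(x)|^2}}\Big).$$
A bounded function of $x$, and possibly of other variables, vanishes on the flat part of $h$ if it tends to $0$ as $\Gamma(x)\to0$, uniformly in all variables.
\end{definition}

For small $\delta$, Lemma~\ref{flat} shows that $c_*=c\sqrt{1+\delta^2}$, and that $h$ is almost affine where $\Gamma$ is small. In the statements below, $\delta_0$, $\eps_*$ and $C$ are positive constants depending only on $n$, $D$, $f$ and $\phi$. Initial data are bounded and uniformly continuous. Our first result is the existence of curved fronts.

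\begin{theorem}\label{th1}
For every translator $h$ of slope $\delta\le\delta_0$, the system \eqref{rd} has a solution $V(x,y-c_*t)$ such that $\|V-U_h\|_\infty\le C\delta$ and $V-U_h$ vanishes on the flat part of $h$.
\end{theorem}

Translators were constructed by Monneau, Roquejoffre and Roussier-Michon \cite{MRR}. They provide the following examples.

\begin{corollary}\label{cor1}
Let $0<\delta\le\delta_0$, let $\Sigma\subset\mathbb S^{n-1}$ be compact and nonempty, and let $\pi(x)=\delta\max_{\nu\in\Sigma}\nu\cdot x$. There is a front $V$ as in Theorem~\ref{th1} with $h(x)=\pi(x)+o(|x|)$ as $|x|\to\infty$.

Suppose that $\Sigma$ is finite and has at least two points, and let $E$ be the set where $\pi$ is not differentiable. Then $h$ can be chosen so that $h-\pi$ is bounded, $\Gamma(x)\to0$ if and only if $\dist(x,E)\to\infty$, and
\be\label{pyr}
\lim_{R\to\infty}\ \sup_{\dist(x,E)\ge R,\ y\in\R}\Big|V(x,y)-\phi\Big(\frac{c}{c_*}(y-\pi(x))\Big)\Big|=0.
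\ee
\end{corollary}

The threshold $\delta_0$ does not depend on the number or the position of the faces. The next result shows that translators are the only possible shapes.

\begin{theorem}\label{th2}
Let $V(x,y-st)$ solve \eqref{rd}. Suppose that $|V(x,y)-\phi(y-h_0(x))|\le\delta$ on $\R^{n+1}$, where $\operatorname{Lip}h_0\le\delta\le\delta_0$. Then there is a translator $h$ of slope at most $\delta$ such that $c_*=s$ and $\|h-h_0\|_\infty\le C\delta$.
\end{theorem}

We turn to uniqueness and stability. Let $h$ and $V$ be as in Theorem~\ref{th1}.

\begin{theorem}\label{th3}
Let $u$ be an entire solution of \eqref{rd}. If $u(t,x,y)-U_h(x,y-c_*t)$ is bounded by $\eps_*$ and vanishes on the flat part of $h$, then $u(t,x,y)\equiv V(x,y-c_*t)$.
\end{theorem}

\begin{theorem}\label{th4}
If $\|u_0-V\|_\infty\le\eps_*$, then the solution $u$ of \eqref{rd} with initial value $u_0$ is global, and
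$$\sup_{x,y}|u(t,x,y)-V(x,y-c_*t)|\le C\|u_0-V\|_\infty\quad\text{for all }t\ge0.$$
If moreover $u_0-V$ vanishes on the flat part of $h$, then the left-hand side tends to $0$ as $t\to\infty$.
\end{theorem}

The last result concerns interfaces whose shape varies in time. They may be unbounded and nonconvex, and their edges may form, merge or spread out.

\begin{theorem}\label{th5}
Let $\operatorname{Lip}h_0\le\delta\le\delta_0$, and let $\gamma$ solve \eqref{mcf} with $\gamma(0,\cdot)=h_0$. If $|u_0(x,y)-\phi(y-h_0(x))|\le\eps\le\eps_*$ on $\R^{n+1}$, then the solution $u$ of \eqref{rd} is global and
$$|u(t,x,y)-\phi(y-\gamma(t,x))|\le C(\eps+\delta)\quad\text{for all }t\ge0,\ (x,y)\in\R^{n+1}.$$
Two such solutions satisfy $\|u(t)-\tilde u(t)\|_\infty\le C\|u_0-\tilde u_0\|_\infty$ for all $t\ge0$.
\end{theorem}

\begin{remark}
For $h_0=0$, the first estimate in Theorem~\ref{th5} is the Lyapunov stability proved in \cite{RW}. We claim no novelty for the existence of V-shaped or rotationally symmetric fronts, which are within the reach of the method of \cite{HS}. In contrast with the scalar theory, our results need a small slope, and the uniqueness and stability are local.
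\end{remark}

The proof starts from the construction in \cite{GLLW}, which develops that of Ninomiya and Taniguchi \cite{NT}. There the planar profile is turned so as to follow the normal of a slowly bending graph. The resulting error is confined to the region where the graph bends. It is absorbed by the gap between the speed of the curved front and the vertical speed of the tangent planar front. In our setting this gap is $c_*-c\sqrt{1+|\nabla h|^2}$, which is comparable to $\Gamma$.

For a system, the sign of the error is of no use. However, $\Gamma$ is a supersolution of the scalar linearization of \eqref{mcf}. It therefore still controls the error after integration against a solution $\rho$ of the adjoint equation. This step is the adjoint method of Evans \cite{E}. The terms which destroy the maximum principle are then moved onto $\rho$ by two integrations by parts, and are bounded by the dissipation of the Fisher information of $\rho$. The identities used for this dissipation are classical, see \cite{GST}; for entropy estimates on adjoint densities in another context, see \cite{Q}. The splitting of a perturbation into a phase and a remainder is also standard \cite{K,RW}.

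Section~2 contains the main estimates and the proofs of Theorem~\ref{th1}, Corollary~\ref{cor1} and Theorem~\ref{th2}. Uniqueness and stability are proved in Section~3. Section~4 treats varying interfaces.

\section{Existence of curved fronts}

From now on, $C$ and the constants in $O(\cdot)$ depend only on $n,D,f,\phi$, while $C_\eta$ may also depend on $\eta$. They never depend on the length of a time interval.

\subsection{Preliminaries}

We recall two standard consequences of (H2), see \cite[Section~3]{S}. First, $\phi'$, $\psi$ and all their derivatives are $O(e^{-\mu|z|})$ for some $\mu>0$. Second, the eigenvalues of $f'(\phi_\pm)-\xi^2D$, $\xi\in\R$, have real part at most $-\lambda$. By the Fourier transform, the linearizations of \eqref{rd} at $\phi_\pm$ are then exponentially stable in $L^\infty(\R^{n+1})$. Hence they have no nonzero bounded solution on $t\le0$, and an entire solution of \eqref{rd} uniformly close to $\phi_\pm$ equals $\phi_\pm$.

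Let $Pv=\ip{\psi}{v}\phi'$, $\cL=\cL_0+D\Delta$ and
$$\cH=L^2\big(\R,\tfrac{\kappa}{2}\sech^2(\kappa z)\,dz\big),\qquad 0<\kappa<\mu/4.$$
The weight has mass one, and $P$ is bounded on $\cH$. We fix $\kappa$ according to the next lemma.

\begin{lemma}\label{spec}
If $\kappa$ is small, then $e^{t\cL_0}$ decays exponentially on $\ker P\subset\cH$, and for every $\eta>0$ one has $\|e^{t\cL_k}\|_{\cH\to\cH}\le C_\eta e^{-t/C_\eta}$ for all $k\ge\eta$.
\end{lemma}

\begin{proof}
Conjugation by $\sech(\kappa z)$ turns $\cL_k$ on $\cH$ into $\cL_k+D(2\kappa\tanh(\kappa z)\partial_z+\kappa^2)$ on $L^2$. For $k$ larger than some $k_1$, the decay follows from the energy estimate. For $k\le k_1$, these operators are uniformly sectorial and continuous in $(k,\kappa)$, so it is enough to locate their spectra.

By (H2), there is $k_0>0$ such that, for $k\le k_0$ and small $\kappa\ge0$, the spectrum in $\{\operatorname{Re}\ge-\lambda/2\}$ is one simple eigenvalue. It does not depend on $\kappa$, because $L^2\subset\cH$. Thus it is $0$, with projection $P$, if $k=0$, and it has negative real part if $k>0$. For $k\in[k_0,k_1]$, we use (H3) and compactness, and decrease $\kappa$.
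\end{proof}

Let $\|\cdot\|$ be the norm of $L^2((t_0,T)\times\R^n;\cH)$. For a function $Y(t,x,z)$, put
\begin{align*}
[Y]&=\|Y_t\|+\sum_{|\alpha|\le2}\|\partial_{x,z}^\alpha Y\|,\\
\mathcal B(Y)&=\|Y_t-\cL Y\|+\sum_{|\alpha|\le1}\|\partial_{x,z}^\alpha Y(t_0)\|_{L^2(\R^n;\cH)}.
\end{align*}

\begin{lemma}\label{L2}
If $[Y]<\infty$, then for every $\eta>0$,
$$[Y]\le C(\|Y\|+\mathcal B(Y)),\qquad \|\nabla Y\|\le\eta\|Y\|+C_\eta\mathcal B(Y).$$
\end{lemma}

\begin{proof}
For the first estimate, test the equation of $\tilde Y=\sech(\kappa z)Y$ with $\tilde Y$ and with $-(\Delta+\partial_z^2)\tilde Y$. For the second, split $Y=Y^<+Y^>$ according to whether the Fourier variable of $x$ satisfies $|k|<\eta$ or $|k|\ge\eta$. Then $\|\nabla Y^<\|\le\eta\|Y\|$. Lemma~\ref{spec}, Duhamel's formula and Plancherel's theorem give $\|Y^>\|\le C_\eta\mathcal B(Y)$. Now apply the first estimate to $Y^>$.
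\end{proof}

\begin{lemma}\label{Linf}
For every $\eta>0$ there is $T_\eta$ such that every smooth bounded $W$ on $[T-T_\eta,T]\times\R^{n+1}$ satisfies
$$\|\nabla W(T)\|_\infty+\|(I-P)W(T)\|_\infty\le\eta\sup|W|+C_\eta\sup|W_t-\cL W|.$$
\end{lemma}

\begin{proof}
First let $W$ be a bounded solution of $W_t=\cL W$ on $t\le0$. Take $\zeta$ with $\hat\zeta\in C_c^\infty(\R^n\setminus\{0\})$, and let $\mathcal G_s$ be the inverse Fourier transform of $\hat\zeta(k)e^{s\cL_{|k|}}$. Then
$$\int\zeta(x)W(t,x,\cdot)\,dx=\int\mathcal G_s(x)W(t-s,x,\cdot)\,dx\quad\text{for all }s>0.$$
By Lemma~\ref{spec} and Duhamel's formula, $e^{s\cL_{|k|}}$ and its $k$-derivatives decay exponentially in $s$ on the support of $\hat\zeta$. Hence $\int\|\mathcal G_s\|_{\cH\to\cH}\,dx\to0$, and the left-hand side is zero. So the Fourier transform of $W$ in $x$ is supported at the origin. Being bounded, $W$ does not depend on $x$. Lemma~\ref{spec} then gives $(I-P)W=0$.

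Suppose that the lemma fails for solutions of $W_t=\cL W$. After translations in $t$ and $x$, there are solutions with $|W_j|\le1$ on $[-j,0]\times\R^{n+1}$ and $|\nabla W_j|+|(I-P)W_j|\ge\eta/3$ at some point $(0,0,z_j)$. If $z_j$ is bounded, a limit of $W_j$ contradicts the previous paragraph. If $z_j\to\pm\infty$ along a subsequence, then $PW_j(0,0,z_j)\to0$. A limit of $W_j(t,x,z+z_j)$ is then a nonzero bounded solution on $t\le0$ of the linearization at $\phi_\pm$, written in a moving frame. This is impossible too.

In general, subtract from $W$ the Duhamel integral of $W_t-\cL W$ starting at $T-T_\eta$. Its spatial $C^1$ norm is at most $C_\eta\sup|W_t-\cL W|$.
\end{proof}

We next consider \eqref{mcf}, which is uniformly parabolic when the gradient is bounded. We use the following classical facts, see \cite{LSU}. If $\operatorname{Lip}h_0\le\delta\le1$, there is a unique solution with initial value $h_0$ which is uniformly Lipschitz in $x$. It is global and smooth for $t>0$, the comparison principle holds, and
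\be\label{adm}
|\nabla\gamma|\le\delta,\qquad|\nabla^j\gamma|\le C_j\delta\quad(j\ge2)
\ee
for $t\ge1$. The factor $\delta$ comes from the linear homogeneous equation satisfied by $\nabla\gamma$. If $h_0$ is first mollified at unit scale, which changes it by $O(\delta)$, then \eqref{adm} holds for $t\ge0$. We call a solution \emph{admissible} if it satisfies \eqref{adm}. Translators give admissible solutions.

Let $\gamma$ be admissible, with $\delta$ small. Put
$$p=\nabla\gamma,\qquad q=\sqrt{1+|p|^2},\qquad b=\frac{cp}{q},\qquad a_{ij}=d\Big(\delta_{ij}-\frac{p_ip_j}{q^2}\Big),$$
$$L=\partial_t-b\cdot\nabla-a_{ij}\partial_{ij},\qquad K=\Big(\sum_{j=2}^4|\nabla^j\gamma|^2\Big)^{1/2},$$
with summation over repeated indices. Then \eqref{mcf} reads $\gamma_t=cq+a_{ij}\partial_{ij}\gamma$. Given $T$, $x_0\in\R^n$ and $\ell\ge1$, let $\rho$ solve the adjoint problem
$$\rho_t+\partial_{ij}(a_{ij}\rho)-\operatorname{div}(b\rho)=0\quad(t<T),\qquad\rho(T)=\rho_{\ell,x_0}:=c_n\ell^{-n}\sech\frac{|x-x_0|}{\ell},$$
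where $c_n$ makes the mass equal to one. The quotient $\rho/\rho_{\ell,x_0}$ solves a parabolic equation with smooth bounded coefficients and terminal value $1$. On bounded time intervals it is thus bounded above and below by positive constants, and it has bounded derivatives. This justifies all integrations by parts below. In particular,
\be\label{dual}
\int\rho\,dx=1,\qquad\frac{d}{dt}\int\rho F\,dx=\int\rho\,LF\,dx
\ee
if $F$ and its derivatives are bounded. We write $g=\sqrt\rho$ and $\|F\|_\rho=\|gF\|$.

The next lemma says that the speed gap controls the bending of the interface.

\begin{lemma}\label{gap}
One has $L(\delta^2-|p|^2)\ge d|\nabla^2\gamma|^2$ and
$$d\|K\|_\rho^2\le\int\rho(T)\big(\delta^2-|p(T)|^2\big)dx+\int\rho(t_0)K(t_0)^2dx\le C\delta^2.$$
\end{lemma}

\begin{proof}
Differentiation of \eqref{mcf} gives $Lp=O(|\nabla^2\gamma|^2)$, and $L\nabla^j\gamma=O(K^2)$ for $j=2,3$. Also, $L(F^2)=2FLF-2a_{ij}\partial_iF\partial_jF$. For small $\delta$, it follows from \eqref{adm} that
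$$L|p|^2\le-d|\nabla^2\gamma|^2,\qquad L\big(|p|^2+|\nabla^2\gamma|^2+|\nabla^3\gamma|^2\big)\le-dK^2.$$
Integrate the second inequality by means of \eqref{dual}, and use $|p(t_0)|\le\delta$.
\end{proof}

We also need to know that $\rho$ varies slowly on average. Set
$$S=|\nabla^2g|+\frac{|\nabla g|^2}{g},\qquad J^2=\sup_{t_0\le t\le T}\int|\nabla g|^2dx+\int_{t_0}^T\!\!\int S^2\,dx\,dt.$$

\begin{lemma}\label{fisher}
One has $J\le C(\ell^{-1}+\|K\|_\rho)$. Moreover, for $\delta\le\sigma\le1$ with $\sigma>0$,
\be\label{comm}
|g_t|+|\nabla g|+|\nabla^2g|\le C(\sigma g+S/\sigma).
\ee
\end{lemma}

\begin{proof}
Let $v=\log\rho$. An integration by parts gives
$$\int\rho|\nabla v|^4=-\int\rho\operatorname{div}(|\nabla v|^2\nabla v)\le C\int\rho|\nabla v|^2|\nabla^2v|.$$
Hence $\int\rho|\nabla v|^4\le C\int\rho|\nabla^2v|^2$, and so $\int S^2\le C\int\rho|\nabla^2v|^2$. Since $\Delta g/g=\frac12\Delta v+\frac14|\nabla v|^2$, we get
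\be\label{boch}
\int\frac{\Delta g}{g}\Delta\rho=\int\rho\Big(\frac14\Delta|\nabla v|^2-\frac12\nabla v\cdot\nabla\Delta v\Big)=\frac12\int\rho|\nabla^2v|^2\ge\frac1C\int S^2.
\ee
With $s=T-t$, the equation of $\rho$ is
\be\label{rhos}
\rho_s=d\Delta\rho+(a_{ij}-d\delta_{ij})\partial_{ij}\rho+\beta\cdot\nabla\rho+\beta_0\rho,
\ee
where $|\beta|\le C\delta$ and $|\nabla\beta|+|\beta_0|\le CK$. We insert it in
$$\frac{d}{ds}\int|\nabla g|^2=-\int\frac{\Delta g}{g}\,\rho_s.$$
The first term is handled by \eqref{boch}. The second contributes at most $C\delta\int S^2$, because $|\nabla^2\rho|\le2gS$. The third contributes
$$-2\int\Delta g\,\beta\cdot\nabla g=\int\big(2\partial_i\beta_j\,\partial_ig\,\partial_jg-|\nabla g|^2\operatorname{div}\beta\big)\le C\int KgS,$$
and the fourth has the same bound. For small $\delta$, we obtain
$$\frac{d}{ds}\int|\nabla g|^2+\frac1C\int S^2\le C\int\rho K^2.$$
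As $\int|\nabla g(T)|^2\le\ell^{-2}$, the bound on $J$ follows. Finally, $|\nabla g|\le\sigma g+S/\sigma$, and \eqref{rhos} gives $|g_t|\le C(S+|\nabla g|+\delta g)$. This proves \eqref{comm}.
\end{proof}

\subsection{Estimates near a bent front}\label{bent}

For an admissible $\gamma$, define
$$\Phi(t,x,z)=\phi(z/q),\qquad\Psi(t,x,z)=\psi(z/q),\qquad u_\gamma(t,x,y)=\Phi(t,x,y-\gamma).$$
A function $U(t,x,y-H(t,x))$ solves \eqref{rd} if and only if
$$\cF(U,H):=U_t-H_tU_z-D\big(\Delta U-2\nabla H\cdot\nabla U_z+(1+|\nabla H|^2)U_{zz}-\Delta H\,U_z\big)-f(U)$$
vanishes. Since $q^2D\Phi_{zz}+cq\Phi_z+f(\Phi)=0$, the error of $u_\gamma$ is
$$r:=\cF(\Phi,\gamma)=\Phi_t-a_{ij}\partial_{ij}\gamma\,\Phi_z-D\big(\Delta\Phi-2p\cdot\nabla\Phi_z-\Delta\gamma\,\Phi_z\big).$$
Thus $|r|+|\nabla r|\le CK$, and each derivative of $r$ is $O(\delta)$.

Let $\delta\le\eps$, with $\eps>0$ small. Let $u_1$ solve \eqref{rd} with $|u_1-u_\gamma|\le\eps$ for $t_0-1\le t\le T$. We compare it with a function $u_2$, and treat two cases together:
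\begin{itemize}
\item $u_2$ is another such solution, and we set $\iota=0$;
\item $u_2=u_\gamma$, and we set $\iota=1$.
\end{itemize}
Put
$$M=\sup_{t_0-1\le t\le T}\|u_1(t)-u_2(t)\|_\infty+\iota\delta,\qquad\cD(t,x)=\sup_y\sum_{|\alpha|\le3}|\partial_{t,x,y}^\alpha(u_1-u_2)|.$$
By interior parabolic estimates, on $[t_0,T]$ each derivative of $u_i-u_\gamma$ is $O(\eps)$, and $\cD\le CM$.

The implicit function theorem gives a unique small $e_i(t,x)$ such that
$$Z_i(t,x,z):=u_i(t,x,z+\gamma+e_i)-\Phi\qquad\text{satisfies}\qquad\ip{\psi}{Z_i}=0.$$
Indeed, the derivative of $\ip{\psi}{Z_i}$ with respect to $e_i$ is close to $1$. If $\iota=1$, then $e_2=0$ and $Z_2=0$. Set
$$\omega=e_1-e_2,\qquad Z=Z_1-Z_2,\qquad W=Z-\omega\phi',$$
so that $\omega=-\ip{\psi}{W}$ and $Z=(I-P)W$. Consider the list
$$\mathbf j=\big(\omega_t,\ \nabla\omega,\ \nabla^2\omega,\ Z_t,\ (\partial_{x,z}^\alpha Z)_{|\alpha|\le2}\big),\qquad\cR=|\mathbf j|+|\nabla\mathbf j|.$$
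It is essential that $\omega$ itself is not in this list. Define $\cR_i$ in the same way from $(Z_i,e_i)$, and let $Q=K+\cR_1+\cR_2$.

Finally, with $\tau=q^{-2}p\cdot\nabla$, we define the corrected phase
\be\label{theta}
\theta=-\omega+\ip{\Psi}{Z}-\ip{z\Psi}{\tau Z}+\ip{z\Psi}{\Phi_z}\tau\omega.
\ee
To first order, the terms with $\tau$ replace integration along a vertical line by integration along the normal to the interface. Since $\ip{\Psi}{Z}=\ip{\Psi-\psi}{Z}$, we have
\be\label{thom}
|\nabla^j(\theta+\omega)|\le C\delta\|\cR\|_\cH\quad\text{for }j=0,1,2.
\ee
Subtracting the equations which define $e_1$ and $e_2$, and their derivatives, gives
\be\label{size}
|\omega|+|\theta|+\cR\le C\cD\le CM,\qquad Q\le C\eps.
\ee
Conversely,
\be\label{back}
\sup_y|u_1-u_2|\le C\big(|\omega|+\sup_z|Z|\big).
\ee

We now derive the equation of $(Z,\omega)$. Let
$$\cL^p=q^2D\partial_z^2+cq\partial_z+f'(\Phi),\qquad\cA_p=D(\Delta-2p\cdot\nabla\partial_z)+\cL^p,$$
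$$\cM(Z,\omega)=Z_t-\cA_pZ-\omega_t\Phi_z+D\big(\Delta\omega\,\Phi_z-2p\cdot\nabla\omega\,\Phi_{zz}\big).$$
If $p$ is constant, then $\cM$ is the linearization of $\cF$ at the planar front of slope $p$, and
\be\label{frozen}
\cM(Z,\omega)=(\partial_t-\cA_p)(Z-\omega\Phi_z).
\ee
In general, let $(U,H)$ lie on the segment joining the two points $(\Phi+Z_i,\gamma+e_i)$. The quantities
$$H_t-cq,\quad\nabla H-p,\quad\Delta H,\quad\nabla U_z,\quad\partial_z^j(U-\Phi)\ \ (0\le j\le2)$$
and their $x$-gradients are $O(Q)$. So the derivative of $\cF$ at $(U,H)$, applied to $(Z,\omega)$, differs from $\cM(Z,\omega)$ by a linear form in $\mathbf j$ whose coefficients are $O(Q)$, together with their $x$-gradients. Integrating along the segment, we get
\be\label{Meq}
\cM(Z,\omega)=-\iota r+F_0,\qquad|F_0|+|\nabla F_0|\le CQ\cR.
\ee
Comparing $\cM$ with its value at $p=0$ then gives
\be\label{Weq}
W_t-\cL W=F,\qquad|F|+|\nabla F|\le C(\eps\cR+\iota K).
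\ee

We measure the difference at time $t_0$ by
$$A=\Big(\int\rho(t_0)\big(\theta^2+\|\cR\|_\cH^2\big)(t_0)\,dx\Big)^{1/2}\le C\Big(\int\rho(t_0)\cD(t_0)^2dx\Big)^{1/2}.$$
The main estimate is the following.

\begin{lemma}\label{key}
If $\eps$ is small enough, independently of $t_0,T,x_0$ and $\ell$, then
\be\label{key0}
\Big(\int\rho_{\ell,x_0}\theta(T)^2dx\Big)^{1/2}+\|\cR\|_\rho\le C\big(A+(\ell^{-1}+\eps)M+\iota\delta\big).
\ee
If $\iota=1$, the right-hand side can be replaced by
\be\label{key1}
C\big(A+\ell^{-1}M+\|K\|_\rho\big).
\ee
\end{lemma}

\begin{proof}
Let $\eta,\sigma\in(0,1)$ be chosen later, and suppose $\eps\le\sigma$. Put
$$N=\|\cR\|_\rho,\qquad B=A+\sigma N+JM/\sigma+\iota\|K\|_\rho.$$

{\it Step 1: $N$ is controlled by $\nabla\theta$.} By \eqref{comm} and $\cR\le CM$,
\be\label{commB}
\big\|(|g_t|+|\nabla g|+|\nabla^2g|)\cR\big\|\le CB.
\ee
Thus $g$ can be moved through the derivatives below at the cost of $CB$. The terms at time $t_0$ are at most $C(A+JM)$. By \eqref{Weq}, we get $\mathcal B(g\nabla W)\le CB$. Lemma~\ref{L2} then yields
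\be\label{hess}
X:=\|\nabla^2W\|_\rho\le C\eta N+C_\eta B.
\ee
The two components of \eqref{Weq} are
$$Z_t-\cL_0Z=(I-P)(D\Delta W+F),\qquad\omega_t=-\ip{\psi}{D\Delta W+F}.$$
The second gives $\|\omega_t\|_\rho\le C(X+B)$. Since $gZ\in\ker P$, the first and Lemma~\ref{spec} give $\|gZ\|\le C(X+B)$. As $\Delta Z=(I-P)\Delta W$, we also have $\mathcal B(gZ)\le C(X+B)$. Hence $[gZ]\le C(X+B)$ by Lemma~\ref{L2}. Since $\nabla W=\nabla Z-\nabla\omega\,\phi'$, the same lemma now gives
$$[g\nabla W]\le C(\|\nabla\omega\|_\rho+X+B).$$
These bounds cover every entry of $\mathbf j$ and $\nabla\mathbf j$, so $N\le C(\|\nabla\omega\|_\rho+X+B)$. With \eqref{thom} and \eqref{hess}, we conclude that, for small $\eta$,
\be\label{slave}
N\le C\|\nabla\theta\|_\rho+C_\eta B,\qquad\|\nabla^2\theta\|_\rho\le C\eta N+C_\eta B.
\ee

{\it Step 2: an energy estimate for $\theta$.} We use the following claim, whose proof comes after that of the lemma.

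\begin{claim}\label{claim}
One has $L\theta=\partial_{ij}G_{ij}+G_0$, where the functions $G_{ij}$ are smooth with bounded derivatives, and
$$|G_{ij}|\le C(\|\cR\|_\cH+\iota K),\qquad|G_0|\le C\|Q\|_\cH(\|\cR\|_\cH+\iota K).$$
\end{claim}

Apply \eqref{dual} to $\theta^2$ and integrate by parts twice:
$$\int\rho(T)\theta(T)^2+d\|\nabla\theta\|_\rho^2\le A^2+2\iint\partial_{ij}(\rho\theta)G_{ij}+2\iint\rho\theta G_0.$$
We have
$$g^{-1}|\nabla^2(\rho\theta)|\le2S|\theta|+4|\nabla g||\nabla\theta|+g|\nabla^2\theta|.$$
By \eqref{thom}, \eqref{size}, \eqref{commB} and \eqref{slave}, the $L^2$ norm of this function is at most $C\eta N+C_\eta B$. Therefore
$$\int\rho(T)\theta(T)^2+d\|\nabla\theta\|_\rho^2\le A^2+\big(C\eta N+C_\eta B+CM\|Q\|_\rho\big)(N+B).$$
By \eqref{slave} and Young's inequality,
$$\int\rho(T)\theta(T)^2+N^2\le C\eta N^2+C_\eta\big(B+M\|Q\|_\rho\big)^2.$$
Note that $N$ is finite. We fix $\eta$, and then $\sigma$, so small that all terms containing $N$ are absorbed by the left-hand side. Using Lemma~\ref{fisher} and $K\le Q$, we obtain
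\be\label{pre}
\Big(\int\rho(T)\theta(T)^2\Big)^{1/2}+N\le C\big(A+(\ell^{-1}+\|Q\|_\rho)M+\iota\|K\|_\rho\big).
\ee

{\it Step 3: the bound on $Q$.} If $\iota=1$, then $Q=K+\cR$ and $M\le2\eps$. For small $\eps$, the term $CMN$ in \eqref{pre} is absorbed, and \eqref{key1} follows. Apply \eqref{key1} to the pairs $(u_i,u_\gamma)$, with the same $\rho$. By \eqref{size} and Lemma~\ref{gap}, it gives $\|\cR_i\|_\rho\le C\eps$. Hence $\|Q\|_\rho\le C\eps$ in both cases, and \eqref{pre} implies \eqref{key0}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim}]
For a function $Y(t,x,z)$, let $\Theta Y=\ip{\Psi}{Y}-\ip{z\Psi}{\tau Y}$. We apply $\Theta$ to \eqref{Meq}.

{\it Step 1: an identity for constant $p$.} We have $\cL^p\Phi_z=0$, $(\cL^p)^*\Psi=0$, $\ip{\Psi}{\Phi_z}=1$ and $\ip{\Psi}{D\Phi_z}=d$. Put $\chi=q^2D(\Psi+2z\Psi_z)-cqz\Psi$. A direct computation gives
\begin{gather*}
(\cL^p)^*(z\Psi)=2q^2D\Psi_z-cq\Psi,\qquad(\cL^p)^*(z^2\Psi)=2\chi,\\
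(\cL^p)^*(z^3\Psi)=3z(\chi+q^2D\Psi).
\end{gather*}
Consequently,
\be\label{orth}
\ip{\Psi}{(d-D)\Phi_z}=\ip{\chi}{\Phi_z}=\ip{z\chi+q^2zD\Psi}{\Phi_z}=0.
\ee
Let $\Delta_p=\Delta-q^2\tau^2$. Then $L=\partial_t-cq\tau-d\Delta_p$ and
$$\cA_p=D\Delta_p+q^2D\tau^2-2q^2D\tau\partial_z+\cL^p.$$
Integration by parts in $z$ gives
\begin{align*}
\Theta(q^2D\tau^2Y)&=q^2\tau^2\ip{D\Psi}{Y}-q^2\tau^3\ip{zD\Psi}{Y},\\
\Theta(-2q^2D\tau Y_z)&=2q^2\tau\ip{D\Psi_z}{Y}-2q^2\tau^2\ip{D(z\Psi)_z}{Y},\\
\Theta(\cL^pY)&=-2q^2\tau\ip{D\Psi_z}{Y}+cq\tau\Theta Y+cq\tau^2\ip{z\Psi}{Y}.
\end{align*}
Adding these equalities, we find
\be\label{ident}
\Theta(\partial_t-\cA_p)Y=L\Theta Y+\Delta_p\Theta_1Y+\tau^2\Theta_2Y,
\ee
where
$$\Theta_1Y=\Theta((d-D)Y),\qquad\Theta_2Y=\ip{\chi}{Y}+q^2\ip{zD\Psi}{\tau Y}.$$

{\it Step 2: the term $\cM(Z,\omega)$.} Still for constant $p$, take $Y=Z-\omega\Phi_z$. Then $\Theta Y=\theta$. By \eqref{orth}, $\Theta_1Y$ and $\Theta_2Y$ involve only $Z$, $\nabla Z$ and $\nabla\omega$. So \eqref{frozen} and \eqref{ident} give
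\be\label{ident2}
\Theta\cM(Z,\omega)=L\theta-\partial_{ij}\tilde G_{ij}
\ee
for arbitrary $(Z,\omega)$. Here $\tilde G_{ij}$ are bounded linear forms in $(Z,\nabla Z,\nabla\omega)$ which depend smoothly on $p$.

Now let $p=\nabla\gamma$, and keep the same formulas for $\theta$ and $\tilde G_{ij}$. The two sides of \eqref{ident2} then differ only by terms in which a derivative falls on a coefficient. Each such term contains a factor $p_t$, $\nabla p$ or $\nabla^2p$, which is $O(K)$. It is also linear in $\mathbf j$, because the undifferentiated $\omega$ occurs only in \eqref{theta}, with the constant coefficient $-1$. Hence \eqref{ident2} holds up to $O(K\|\cR\|_\cH)$.

{\it Step 3: the term $r$.} Fix a point $(t_1,x_1)$. In this step, $p$, $q$, $\Phi$, $\Psi$ and the coefficients of all operators are frozen at that point. Let $\omega^0=\gamma-p\cdot x-cqt$. The error $r$ is a smooth function of $z$ and of
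$$\nabla\omega^0,\quad\nabla^2\omega^0,\quad\nabla^3\omega^0,\quad\omega^0_t,\quad\nabla\omega^0_t,$$
and it vanishes when these quantities do. At $(t_1,x_1)$, they and their $x$-gradients are $O(K)$.

The derivative of $\phi(z/q)$ with respect to $p$, in the direction $\nabla\omega^0$, is $-z\Phi_z\tau\omega^0$. By \eqref{frozen}, the linear part of $r$ is thus $(\partial_t-\cA_p)Y^0$, where
$$Y^0=-(\omega^0+z\tau\omega^0)\Phi_z.$$
The remainder and its $x$-gradient are $O(K^2)$ at $(t_1,x_1)$, uniformly in $z$. By \eqref{orth},
\begin{gather*}
\Theta Y^0=-\omega^0+\ip{z^2\Psi}{\Phi_z}\tau^2\omega^0,\qquad\Theta_1Y^0=\ip{z^2\Psi}{(d-D)\Phi_z}\tau^2\omega^0,\\
\Theta_2Y^0=-q^2\ip{z^2D\Psi}{\Phi_z}\tau^2\omega^0.
\end{gather*}
Since $\gamma$ solves \eqref{mcf}, $L\omega^0$ is a smooth function of $(\nabla\omega^0,\nabla^2\omega^0)$ which vanishes to second order at the origin. Hence $L\Theta Y^0=O(K^2)$ at $(t_1,x_1)$. The other two terms in \eqref{ident} are fourth derivatives of $\gamma$. As the point was arbitrary,
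$$\Theta r=\sum_{|\alpha|=4}c_\alpha(\nabla\gamma)\partial^\alpha\gamma+O(K^2)$$
with smooth functions $c_\alpha$. Moving two derivatives outside, we get $\Theta r=\partial_{ij}G^0_{ij}+O(K^2)$ with $|G^0_{ij}|\le CK$.

Finally, $|\Theta F_0|\le C\|Q\|_\cH\|\cR\|_\cH$ by \eqref{Meq} and $\kappa<\mu/4$. The claim follows with $G_{ij}=\tilde G_{ij}-\iota G^0_{ij}$.
\end{proof}

We now pass from averages to pointwise values. The next lemma takes the place of the comparison principle.

\begin{lemma}\label{half}
There are $\eps_0>0$, $\ell_*\ge1$ and $T_*>0$ such that, if $\eps\le\eps_0$, $\ell=\ell_*$ and $T-t_0\ge T_*$, then
$$\sup_y|u_1-u_2|(T,x_0,y)\le\frac12\sup_{t_0-1\le t\le T}\|u_1(t)-u_2(t)\|_\infty+C(A+\iota\delta).$$
\end{lemma}

\begin{proof}
If $T-t_0\ge T_\eta$, then Lemma~\ref{Linf}, \eqref{size} and \eqref{Weq} give
$$\|\nabla\omega(T)\|_\infty+\|Z(T)\|_\infty\le C\eta M+C_\eta(\eps M+\iota\delta).$$
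Since $\int|x-x_0|\rho_{\ell,x_0}\le C\ell$, it follows from \eqref{thom} that
$$|\omega(T,x_0)|\le\int\rho_{\ell,x_0}|\theta(T)|\,dx+C\eps M+C\ell\|\nabla\omega(T)\|_\infty.$$
By \eqref{back} and \eqref{key0},
$$\sup_y|u_1-u_2|(T,x_0,y)\le CA+C(\ell^{-1}+\ell\eta)M+C_\eta\ell(\eps M+\iota\delta).$$
Choose $\ell=\ell_*$ large, then $\eta$ small, and then $\eps_0$ small. Set $T_*=T_\eta$.
\end{proof}

\begin{lemma}\label{global}
There is $\eps_1\in(0,\eps_0)$ with the following property. Let $\gamma$ be admissible on $[0,\infty)$ with $\delta\le\eps_1$, and let $\|u_0-u_\gamma(0)\|_\infty\le\eps_1$. Then the solution $u$ is global, and
$$\|u(t)-u_\gamma(t)\|_\infty\le C\big(\|u_0-u_\gamma(0)\|_\infty+\delta\big)\le\eps_0\quad\text{for all }t\ge0.$$
Two such solutions satisfy $\|u(t)-\tilde u(t)\|_\infty\le C\|u_0-\tilde u_0\|_\infty$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $(u_1,u_2)$ be $(u,u_\gamma)$ or $(u,\tilde u)$, and let $m(T)=\sup_{0\le t\le T}\|u_1(t)-u_2(t)\|_\infty$. If $\eps_1$ is small, Gronwall's inequality shows that the solutions exist on $[0,T_*+1]$ and that $m(T_*+1)\le C(m(0)+\iota\delta)$. Take $t_0=1$. By \eqref{size}, applied at time $1$, we have $A\le C(m(0)+\iota\delta)$ for every $T$ and $x_0$.

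As long as the solutions remain within $\eps_0$ of $u_\gamma$, Lemma~\ref{half} thus gives
$$m(T)\le\tfrac12m(T)+C(m(0)+\iota\delta).$$
For the pair $(u,u_\gamma)$ and small $\eps_1$, this implies $m(T)\le\eps_0/2$. By continuation, $u$ is global and the inequality holds for all $T$. It then holds for the pair $(u,\tilde u)$ as well.
\end{proof}

\subsection{Proof of Theorem~\ref{th1}}

Let $h$ be a translator of slope $\delta\le\delta_0\le\eps_1$, and let $\gamma=h+c_*t$. Then $u_\gamma=U_h(x,y-c_*t)$. We first show that, backward in time, $\rho$ concentrates on the flat part of $h$.

\begin{lemma}\label{flat}
\begin{itemize}
\item[(i)] If $\Gamma(x_j)\to0$, then a subsequence of $h(x_j+\cdot)-h(x_j)$ converges in $C^\infty_{loc}$ to a linear function of slope $\delta$. In particular, $K$ vanishes on the flat part and $c_*=c\sqrt{1+\delta^2}$.
\item[(ii)] If $F(x)$ vanishes on the flat part, then $\int\rho(t_0)F^2dx\to0$ as $T-t_0\to\infty$, uniformly in $x_0$ and $\ell$.
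\item[(iii)] Let $u$ be a bounded solution of \eqref{rd} for $t\ge0$ such that $u(0)-U_h$ vanishes on the flat part. Then, at each time $t>0$, so do $u-u_\gamma$ and all its derivatives.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{adm}, a subsequence converges to some $h_\infty$. The function $\Gamma_\infty=\delta^2-|\nabla h_\infty|^2$ is nonnegative and vanishes at $0$. By Lemma~\ref{gap}, it satisfies $L\Gamma_\infty\ge d|\nabla^2h_\infty|^2$ for the limiting operator $L$. The strong maximum principle gives $\Gamma_\infty\equiv0$, and hence $\nabla^2h_\infty\equiv0$. Such sequences $x_j$ exist by the definition of $\delta$, so \eqref{mcf} gives the value of $c_*$.

(ii) The equation $a_{ij}\partial_{ij}h=c_*-cq$ and $c>0$ imply $\Gamma\le CK$. By \eqref{dual} and Lemma~\ref{gap}, $\int\rho(t)\Gamma\,dx$ is nondecreasing in $t$, and
$$(T-t_0)\Big(\int\rho(t_0)\Gamma\,dx\Big)^2\le\|\Gamma\|_\rho^2\le C\|K\|_\rho^2\le C\delta^2.$$
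For every $s>0$, the function $F^2-s$ is bounded above by a multiple of $\Gamma$. This proves (ii).

(iii) Let $v=u-u_\gamma$ and $\Gamma(x_j)\to0$. The function $|v_t-D(\Delta v+v_{yy})|$ is bounded by a multiple of $|v|+K$. By (i), $\sup_{x,y}e^{-|x-x_j|}(|v(0)|+K)\to0$. Gronwall's inequality in this weighted norm gives $\sup_{x,y}e^{-|x-x_j|}|v(t)|\to0$, locally uniformly in $t$. The derivatives follow by interpolation.
\end{proof}

\begin{lemma}\label{conv}
Let $u_1,u_2$ solve \eqref{rd} with $|u_i-u_\gamma|\le\eps_0$ for all $t\ge0$. If both functions $u_i(0)-U_h$ vanish on the flat part, then $\|u_1(t)-u_2(t)\|_\infty\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Fix $t_0\ge1$. By Lemma~\ref{flat}(iii), $\cD(t_0,\cdot)$ vanishes on the flat part. By Lemma~\ref{flat}(ii), $A\to0$ as $T\to\infty$, uniformly in $x_0$. Lemma~\ref{half} gives
$$\limsup_{T\to\infty}\|u_1(T)-u_2(T)\|_\infty\le\frac12\sup_{t\ge t_0-1}\|u_1(t)-u_2(t)\|_\infty.$$
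Letting $t_0\to\infty$ shows that the left-hand side is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
{\it Step 1: construction of $V$.} Let $u$ be the solution with initial value $U_h$, and put
$$u^s(t,x,y)=u(t+s,x,y+c_*s),\qquad s\ge0.$$
This shift leaves $u_\gamma$ unchanged, so $|u^s-u_\gamma|\le C\delta$ by Lemma~\ref{global}. By Lemma~\ref{flat}(iii) and Lemma~\ref{conv}, $\|u^s(t)-u(t)\|_\infty\to0$ as $t\to\infty$, for each $s$.

Along some sequence $s_j\to\infty$, the functions $u^{s_j}$ converge in $C^\infty_{loc}$ to an entire solution. This solution is invariant under all the shifts above. It therefore has the form $V(x,y-c_*t)$, and $\|V-U_h\|_\infty\le C\delta$.

{\it Step 2: an averaged bound.} Let $\theta$ be the corrected phase of the pair $(u,u_\gamma)$, and let $\theta_V(x)$ be that of $(V(x,y-c_*t),u_\gamma)$. Since $\psi$ decays exponentially, $\theta(s_j,\cdot)\to\theta_V$ pointwise and boundedly. Apply \eqref{key1} and Lemma~\ref{gap} with $t_0=1$ and $T=s_j$. By Lemma~\ref{flat}, both $A$ and $\int\rho(1)K^2$ tend to zero. Hence
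\be\label{avg}
\int\rho_{\ell,x_0}\theta_V^2\,dx\le C\Big(\ell^{-2}+\int\rho_{\ell,x_0}\Gamma\,dx\Big)\quad\text{for all }\ell\ge1,\ x_0\in\R^n.
\ee

{\it Step 3: the behavior on the flat part.} Let $\Gamma(x_j)\to0$ and $z_j\in\R$. It is enough to show that $(V-U_h)(x_j,h(x_j)+z_j)\to0$ along a subsequence.

If $z_j\to\pm\infty$, the translates of $V(x,y-c_*t)$ around these points converge along a subsequence to an entire solution within $C\delta$ of $\phi_\pm$. For small $\delta_0$, this solution equals $\phi_\pm$, as required.

Now let $z_j$ be bounded. Along a subsequence, $h(x_j+\cdot)-h(x_j)$ converges to a linear function $h_\infty$ of slope $\delta$, and $V(x_j+x,h(x_j)+y)$ converges to some $V_\infty$. We must prove that $V_\infty=U_{h_\infty}$. Apply Section~\ref{bent} to the interface $h_\infty+c_*t$ and the pair
$$u_1=V_\infty(x,y-c_*t),\qquad u_2=U_{h_\infty}(x,y-c_*t).$$
Both are exact solutions, so we take $\iota=0$. Replacing $x_0$ by $x_j+x_0$ in \eqref{avg}, we see that their corrected phase $\theta_\infty$ satisfies
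\be\label{avg2}
\int\rho_{\ell,x_0}\theta_\infty^2\,dx\le C\ell^{-2}\quad\text{for all }\ell\ge1,\ x_0\in\R^n.
\ee
Fix $x_0$, $T=0$ and $\ell=\ell_*$. The operator $L$ now has constant coefficients. So $\rho(t_0)$ is a translate of the convolution of $\rho_{\ell_*,x_0}$ with a Gaussian of covariance $2|t_0|(a_{ij})$. For $|t_0|\ge4\ell_*^2$, it is bounded by $C\rho_{\sqrt{|t_0|},x'}$ for some $x'$. Thus \eqref{avg2} gives $\int\rho(t_0)\theta_\infty^2\to0$ as $t_0\to-\infty$.

Moreover, \eqref{key0} and $A\le CM$ give $\int_{-\infty}^0\int\rho\|\cR\|_\cH^2\,dx\,dt<\infty$. Hence $A\to0$ along some sequence $t_0\to-\infty$. By Lemma~\ref{half},
$$\sup_y|V_\infty-U_{h_\infty}|(x_0,y)\le\tfrac12\|V_\infty-U_{h_\infty}\|_\infty.$$
Since $x_0$ is arbitrary, $V_\infty=U_{h_\infty}$.
\end{proof}

\subsection{Proofs of Corollary~\ref{cor1} and Theorem~\ref{th2}}

\begin{proof}[Proof of Corollary~\ref{cor1}]
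We use \cite[Theorems~1.1 and 1.2]{MRR}, with $c_0=c/d$, $\cot\alpha=\delta$ and the graph reflected. They give a smooth convex $h$ such that $h+c\sqrt{1+\delta^2}\,t$ solves \eqref{mcf} and $h=\pi+o(|x|)$. If $\Sigma$ is finite, they give such an $h$ for which $h-\pi$ is bounded and tends to $0$ as $\dist(x,E)\to\infty$. Convexity implies $\sup|\nabla h|=\delta$, so Theorem~\ref{th1} applies.

Let $\Sigma$ be finite. If $\dist(x_j,E)\to\infty$, then $\nabla h(x_j)-\nabla\pi(x_j)\to0$ by \eqref{adm} and interpolation. Hence $\Gamma(x_j)\to0$, and \eqref{pyr} follows.

Conversely, suppose that $\Gamma(x_j)\to0$ while $\dist(x_j,E)$ is bounded. By Lemma~\ref{flat}(i), we may assume that $x_j\in E$. Along a subsequence, the maximum defining $\pi(x_j)$ is attained at two fixed points $\nu\ne\nu'$. Then
$$h(x_j+x)-h(x_j)\ge\delta\max(\nu\cdot x,\nu'\cdot x)-2\|h-\pi\|_\infty.$$
No linear function satisfies this lower bound, which contradicts Lemma~\ref{flat}(i).
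\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $\gamma$ be the admissible solution starting from the mollification of $h_0$. Since $z\phi'(z)$ is bounded, $\|V-u_\gamma(0)\|_\infty\le C\delta$. For small $\delta_0$, Lemma~\ref{global} gives
$$|\phi(y-h_0(x)-st)-\phi(y-\gamma(t,x))|\le C\delta.$$
As $\phi$ is nonconstant and has limits, $\sup_z|\phi(z+\xi)-\phi(z)|\ge\min(|\xi|,1)/C$ for all $\xi$. Therefore $|\gamma(t,\cdot)-st-h_0|\le C\delta$ for all $t\ge0$.

Let $\mathcal S_t$ be the flow of \eqref{mcf} followed by subtraction of $st$. The functions $H_\xi=\sup_{t\ge\xi}(\gamma(t,\cdot)-st)$ are $\delta$-Lipschitz and decrease to a limit $H$ as $\xi\to\infty$. By comparison, $\mathcal S_tH_\xi\ge H_{\xi+t}$, and so $\mathcal S_tH\ge H$. Thus $\mathcal S_tH$ is nondecreasing in $t$. By comparison with $\gamma$, it stays within $C\delta$ of $h_0$. By \eqref{adm}, it converges in $C^\infty_{loc}$ to a stationary solution $h$, which is the required translator.
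\end{proof}

\section{Uniqueness and stability of curved fronts}

We set $\eps_*=\eps_1/2$, and decrease $\delta_0$ so that $\|V-U_h\|_\infty\le\eps_1/2$ in Theorem~\ref{th1}. In this section, $\gamma=h+c_*t$.

\subsection{Proof of Theorem~\ref{th3}}

\begin{proof}
Take $u_1=u$ and $u_2=V(x,y-c_*t)$. Their difference vanishes on the flat part, uniformly in $(t,y)$, and its derivatives are bounded. By Lemma~\ref{flat}(i) and interpolation, $\sup_t\cD(t,\cdot)$ also vanishes on the flat part. Fix $T$ and $x_0$, and let $t_0\to-\infty$. Then $A\to0$ by Lemma~\ref{flat}(ii), and Lemma~\ref{half} gives
$$\sup_y|u_1-u_2|(T,x_0,y)\le\tfrac12\sup_{\R\times\R^{n+1}}|u_1-u_2|.$$
Since $T$ and $x_0$ are arbitrary, $u_1\equiv u_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{th4}}

\begin{proof}
Both $u_0$ and $V$ are within $\eps_1$ of $U_h$. By Lemma~\ref{global}, $u$ is global, stays within $\eps_0$ of $u_\gamma$, and satisfies the stated inequality. If $u_0-V$ vanishes on the flat part, then so does $u_0-U_h$, by Theorem~\ref{th1}. The convergence follows from Lemma~\ref{conv}.
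\end{proof}

\section{Fronts with varying interfaces}

Section~\ref{bent} does not require the interface to be a translator, so only the regularity of $h_0$ remains to be dealt with.
\medskip

\begin{proof}[Proof of Theorem~\ref{th5}]
Let $\tilde\gamma$ be the admissible solution of \eqref{mcf} starting from the mollification of $h_0$. The comparison principle for \eqref{mcf} gives $|\tilde\gamma-\gamma|\le C\delta$ for all $t\ge0$. Since $\phi'$ and $z\phi'$ are bounded,
$$|u_{\tilde\gamma}(t,x,y)-\phi(y-\gamma(t,x))|\le C\delta.$$
In particular, $\|u_0-u_{\tilde\gamma}(0)\|_\infty\le\eps+C\delta\le\eps_1$ if $\delta_0$ is small. Both assertions now follow from Lemma~\ref{global}.
\end{proof}

\end{document}
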